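# Failure of Bukhgeim–Klibanov uniqueness for the wave equation without a geometric condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** One boundary measurement determines a time-independent potential in the wave equation if the initial state does not vanish and the observed part of the boundary satisfies a convexity condition. We show that this is false for general observation sets. In every dimension $d\ge2$ we construct a small, smooth, real potential $q\not\equiv0$ and a smooth Dirichlet input for which $q$ and $0$ produce the same flux for all time. The initial state is the constant $1$ and there is no interior source. The examples include a cube observed on two opposite faces and smooth bounded domains.

## 1. Introduction

Let $y[q]$ solve
$$
\partial_t^2y-\Delta y+qy=0\ \text{ in }\Omega,\qquad y=g\ \text{ on }\partial\Omega,\qquad (y,\partial_ty)|_{t=0}=(y^0,y^1),\tag{1.1}
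$$
where $q$ is independent of time, the data are known, and $|y^0|\ge c>0$. Does the flux $\partial_ny[q]$ on $(0,T)\times\Gamma$, with $\Gamma\subset\partial\Omega$, determine $q$?

**Previous results.** Bukhgeim and Klibanov [BK] proved uniqueness by Carleman estimates. Lipschitz stability holds for large $T$ under the multiplier condition on $\Gamma$; see [IY] and [BEO, Theorem 1.1]. Stefanov and Uhlmann [SU] proved uniqueness in regions swept out by strictly convex hypersurfaces.

For arbitrary $\Gamma$, uniqueness and logarithmic stability are due to Bellassoued [B]; see also [BY]. Baudouin, Ervedoza and Osses [BEO] sharpened the estimate and proved convergence of a finite-difference approximation on the square. These results assume that the coefficient is already known near a large part of the boundary.

To my knowledge, it has been open whether that assumption can be dropped. There were reasons to expect that it can. Waves with time-independent coefficients have unique continuation from any $\Gamma$ [T], and the measurements for all inputs on any $\Gamma$ determine $q$ [KKL]. The counterexamples to unique continuation of Alinhac–Baouendi [AB] and Liao–Lü–Zhang [LLZ] use time-dependent potentials, so they do not decide the question.

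**The new result.** The assumption cannot be dropped. Write points as $(x,z)$ with $x\in\mathbb R$, and let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^{d-1}$. Consider three geometries.

- **(A)** $\Omega=(0,\pi)^d$, and $\Gamma$ consists of the faces $x=0$ and $x=\pi$.
- **(B)** $\Omega=(0,\pi)\times\mathbb T$, and $\Gamma=\partial\Omega$.
- **(C)** $\Omega\subset\mathbb R^d$ is a smooth bounded domain whose boundary contains $\Sigma=\{0\}\times(0,\pi)^{d-1}$, and $\Gamma\Subset\Sigma$. For some $x_0\in(0,1)$ and some smooth bounded domain $\mathcal O\supset[0,\pi]^{d-1}$, we have $(0,x_0)\times\mathcal O\subset\Omega$ and $(0,x_0)\times\partial\mathcal O\subset\partial\Omega$.

An example of (C) is a smoothly capped cylinder containing an obstacle with a flat face perpendicular to the axis.

**Theorem.** *Let $d\ge2$, let $(\Omega,\Gamma)$ be as in (A), (B) or (C), and take $y^0=1$, $y^1=0$. There are a real $q\in C^\infty(\overline\Omega)$, $q\not\equiv0$, and a real Dirichlet datum $g$ such that $y[q],y[0]\in C^\infty([0,\infty)\times\overline\Omega)$ and*
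$$
\partial_ny[q]=\partial_ny[0]\quad\text{on }(0,\infty)\times\Gamma .
$$
*The potential vanishes to infinite order on $\partial\Omega$, and $\Gamma\subset\operatorname{supp}q$. For any given $r$ and $T$, the norms $\|q\|_{C^r}$ and $\|y[0]-1\|_{C^r([0,T]\times\overline\Omega)}$ can be made arbitrarily small.*

**Consequences.**

1. *The square.* Let $\Gamma$ be a union of edges. Uniqueness for large $T$ and all smooth compatible data with $|y^0|\ge c>0$ holds if and only if $\Gamma$ contains two adjacent edges. Sufficiency is [BEO, Theorem 1.1]. Necessity is case (A).
2. *The inverse source problem.* The difference $u=y[0]-y[q]$ solves $\partial_t^2u-\Delta u=qR$, where $R=y[q]$ and $R|_{t=0}=1$. It has zero initial data, zero Dirichlet data and zero flux on $\Gamma$. So uniqueness also fails for the linear problem. By (B), a foliation by flat hypersurfaces cannot replace a strictly convex one.
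3. *Discretization.* By [BEO, Lemma 4.3], there are discrete data, depending only on the continuous data and on $q|_{\partial\Omega}$, for which the discrete measurements of the cell averages of $q$ converge to the continuous measurement. In (A), rescaled to the unit square, $q$ and $0$ give the same limit. So the convergence theorem [BEO, Theorem 1.6] is false without its assumption that $q$ is known near two adjacent edges.

The input $g$ depends on $q$. The theorem says nothing about generic inputs, or about sets $\Gamma$ satisfying the geometric control condition.

**Method.** We build $q$ from oscillating layers accumulating at $x=0$. Each layer is a high-frequency function for its own Schrödinger operator. The wave it launches from the state $1$ then leaves only a Gevrey-smooth signal on $\Gamma$. However, the layers together reflect a boundary wave of frequency $K$ with strength at least $e^{-2\log^2K}$, which is far larger than that signal. We invert the reflection operator and cancel the signal exactly.

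Accumulating layers are classical in non-uniqueness constructions such as [AB]. Section 5 uses correctors in the manner of periodic homogenization. The proof needs only standard facts about linear elliptic and wave equations.

## 2. The potential

The construction has one parameter $k_0$, always taken sufficiently large, and $k\ge k_0$. Constants $c,C>0$ are independent of $k_0$, $k$ and the frequencies $\lambda,\nu$ below. We write $\langle\cdot\rangle$ for the mean over $\mathbb T$ and $e_\nu=e^{i\nu\cdot z}$. The sets $\{z_i\in\pi\mathbb Z\}$ are called *walls*.

Put $\beta=0.99$ and
$$
\delta_k=2^{-k},\quad L_k=k\log2,\quad I_k=(\delta_k/2,2\delta_k),\quad \ell_k=2^{\lfloor k^{3/2}\rfloor},\quad m_k=\ell_k^5,\quad h_k=e^{-L_k^2/2+C_0k},
$$
with $C_0$ fixed below. As $k\to\infty$,
$$
2^k=\ell_k^{o(1)},\quad \ell_{k+1}=\ell_k^{1+o(1)},\quad \ell_{k+1}/\ell_k\to\infty,\quad m_k=h_k^{-o(1)},\quad \ell_k^{-k}\le h_k .\tag{2.1}
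$$
When $k$ is fixed we often drop it from the notation.

### Norms

For $u=\sum_j\int\hat u(\xi,j)e^{ix\xi}e_j\,d\xi$ on $\mathbb R\times\mathbb T$ and $0\le\rho\le1$, set
$$
\|u\|_{k,\rho}=\sum_j\int|\hat u(\xi,j)|\,e^{\rho|\delta_k\xi|^\beta+\rho|j/m_k|^\beta}d\xi,\qquad \|u\|_k=\|u\|_{k,1}.
$$
These are Banach algebra norms. They dominate the supremum norm and decrease with $k$. A Fourier multiplier has norm at most the supremum of its symbol. Since $se^{-\epsilon s^\beta}\le\epsilon^{-1/\beta}$,
$$
\|\partial_xu\|_{k,\rho-\epsilon}\le\epsilon^{-1/\beta}\delta_k^{-1}\|u\|_{k,\rho},\qquad
\|\nu\cdot\nabla_zu\|_{k,\rho-\epsilon}\le\epsilon^{-1/\beta}|\nu|m_k\|u\|_{k,\rho}.\tag{2.2}
$$
If $F(x)$ is supported in $I_k$ and $\operatorname{Re}\kappa\ge0$, then
$$
\Big|\int e^{-2\kappa x}F\,dx\Big|\le Ce^{-c(\delta_k|\kappa|)^\beta}\|F\|_{k,1/2}.\tag{2.3}
$$
To see this, integrate by parts $n=\lfloor c(\delta_k|\kappa|)^\beta\rfloor$ times and use (2.2) with $\epsilon=1/(2n)$.

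### Profiles

"Gevrey" will mean Gevrey of order $1.005<1/\beta$. The Fourier transform of a compactly supported or periodic Gevrey function is integrable against $e^{|\xi|^\beta}$.

Fix a Gevrey function $\chi\ge0$ supported in $[0.6,1.8]$ with $\sum_{k\in\mathbb Z}\chi(2^kx)^2=1$ for $x>0$. Fix nonzero real Gevrey functions $\theta_0,\theta_1$ on $\mathbb T$, even in each variable, whose supports are disjoint from each other and from the walls. Set
$$
a_k(x)=\chi(2^kx)e^{-\frac12\log^2x},\qquad p_k=c_k\,a_k(x)\,\theta_0(\ell_kz)\,\theta_1(\ell_{k+1}z)\cos(m_kz_1),
$$
with $c_k>0$ chosen so that $\langle p_k^2\rangle=a_k^2$. The three scales separate, so $c_k^{-2}\to\frac12\langle\theta_0^2\rangle\langle\theta_1^2\rangle$.

We have $a_k(\delta_ks)=e^{-L_k^2/2}\chi(s)\,s^{L_k}e^{-\frac12\log^2s}$. The product of the last two factors is holomorphic and bounded by $e^{Ck}$ in a fixed neighbourhood of $[0.6,1.8]$. Hence $\|p_k\|_k\le h_k$ for a suitable $C_0$.

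In taking up to two derivatives of $p_k$, a derivative that misses the cosine costs at most $C\ell^2=Cm\ell^{-3}$. Thus
$$
\|(\partial_{z_1}^2+m^2)p_k\|_k+\|\partial^2p_k\|_k\le Cm^2\ell^{-3}h\tag{2.4}
$$
for every second-order partial derivative $\partial^2\neq\partial_{z_1}^2$.

Let $Z_k$ be the closed $\pi\ell_k^{-4}$-neighbourhood of $\operatorname{supp}p_k$. It lies in $I_k\times\mathbb T$ and avoids the walls. The sets $Z_k$ are pairwise disjoint. Indeed, only consecutive intervals $I_k$ meet, and the supports of $\theta_1(\ell_{k+1}z)$ and $\theta_0(\ell_{k+1}z)$ are at distance at least $c/\ell_{k+1}$.

**Lemma 1.** *For each $k$ there are real functions $q_k=\psi_0,\psi_1,\dots,\psi_\ell$, supported in $Z_k$, even and $2\pi/\ell$-periodic in each $z_i$, such that*
$$
(-\Delta+q_k)\psi_{j+1}=\psi_j,\qquad \|\psi_j\|_k\le2m^2h\,(5/m^2)^j,\tag{2.5}
$$
$$
\|m^{2j-2}\psi_j-p_k\|_k\le C\ell^{-2}h\qquad(0\le j\le3).\tag{2.6}
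$$

*Proof.* Let $\mathcal B$ be the complete metric space of real $Q$ with the stated symmetries and $\|Q\|_k\le1$. Let $C_Q(t)=\cos(t\sqrt{-\Delta+Q})$ be the wave propagator on $\mathbb R\times\mathbb T$. Duhamel's formula gives, in operator norm for $\|\cdot\|_k$ and for $0\le t\le1$,
$$
\|C_Q(t)\|\le\cosh t\le2,\qquad \|C_Q(t)-C_{Q'}(t)\|\le2t^2\|Q-Q'\|_k .
$$
With $\tau=\pi/m$, define
$$
\Pi_Q=\tfrac12(I-C_Q(\tau)),\qquad U_Q=\tfrac12\int_0^\tau(\tau-t)C_Q(t)\,dt .
$$
These operators commute, enlarge supports by at most $\tau$, and satisfy $(-\Delta+Q)U_Q=\Pi_Q$. Moreover,
$$
\|\Pi_0\|\le1,\quad \|\Pi_Q-\Pi_{Q'}\|\le\tau^2\|Q-Q'\|_k,\quad \|U_Q\|\le5m^{-2},\quad \|U_Q-U_0\|\le\tau^4 .
$$
In particular $\|\Pi_Q\|^\ell\le(1+\tau^2)^\ell\le2$.

The map $Q\mapsto m^2\Pi_Q^\ell p_k$ sends $\mathcal B$ into itself and has Lipschitz constant at most $2\pi^2\ell h<1$. Let $q_k$ be its fixed point, and put
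$$
\psi_j=m^2U_{q_k}^j\Pi_{q_k}^{\ell-j}p_k .
$$
This gives (2.5) and the symmetries. The support property follows from $\ell\tau=\pi\ell^{-4}$.

For (2.6), replacing $q_k$ by $0$ in the operators changes $m^{2j-2}\psi_j$ by at most $C\ell m^{-2}h$. The resulting function is $\varphi(\sqrt{-\Delta}/m)p_k$, where $\varphi(s)=s^{-2j}\sin^{2\ell}(\pi s/2)$. Since $|\varphi(s)-1|\le C\ell|s^2-1|$, (2.4) finishes the proof. ∎

Define
$$
q=\sum_{k\ge k_0}q_k .
$$
We have $\sum\|q_k\|_k\le1$ and $\|q_k\|_{C^r}\le C_rm_k^{r+2}h_k$. By (2.1), $q$ is smooth, vanishes for $x\le0$, and tends to $0$ in $C^\infty$ as $k_0\to\infty$.

Since $\sup|p_k|\ge a_k(\delta_k)=e^{-L_k^2/2}$, (2.6) shows that every $q_k$ is nonzero. By periodicity, $\{x=0\}\subset\operatorname{supp}q$.

## 3. The stationary problem

Let $M=(0,\pi/2)\times\mathbb T$. We use the bilinear pairing $(u,v)=\int_0^{\pi/2}\langle uv\rangle dx$ and write $\|\cdot\|$ for the corresponding $L^2$ norm. Let $A=-\Delta+q$, with the Dirichlet condition at $x=0$ and the Neumann condition at $x=\pi/2$.

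Put $\Lambda=4^{k_0}$ and let $\operatorname{Re}\lambda\ge\Lambda$. For $s\ge0$,
$$
|\lambda^2+s|=|\lambda+i\sqrt s|\,|\lambda-i\sqrt s|\ge\operatorname{Re}\lambda\,(|\lambda|^2+s)^{1/2}.\tag{3.1}
$$
Hence $G=(\lambda^2+A)^{-1}$ has norm at most $1$. For $\nu\in\mathbb Z^{d-1}$ set
$$
\kappa_\nu=(\lambda^2+\nu\cdot\nu)^{1/2},\qquad E_\nu=\frac{\cosh(\kappa_\nu(\pi/2-x))}{\cosh(\kappa_\nu\pi/2)}e_\nu,\qquad P_\nu=E_\nu-G(qE_\nu),
$$
where $\operatorname{Re}\kappa_\nu>0$. Then $E_\nu$ and $P_\nu$ solve the homogeneous equation with potentials $0$ and $q$, and equal $e_\nu$ at $x=0$. Both have norm at most $C$. Green's formula gives
$$
\langle e_{-\nu}\,\partial_xGf|_{x=0}\rangle=(f,P_{-\nu}).\tag{3.2}
$$
The *reflection matrix* is
$$
S_{\nu\nu'}(\lambda)=(qE_{\nu'},P_{-\nu}).
$$
Since $G$ is symmetric for the pairing, $S_{\nu\nu'}=S_{-\nu',-\nu}$.

We will invert $S$ in the region
$$
\mathcal R=\{\operatorname{Re}\lambda\ge\Lambda+|\operatorname{Im}\lambda|^{0.9}\}.
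$$
Write $K=K_\nu=|\lambda|+|\nu|$. We always have $\operatorname{Re}\kappa_\nu\ge\operatorname{Re}\lambda$, and $\operatorname{Re}\kappa_\nu\ge|\nu|/2$ if $|\nu|\ge2|\lambda|$. Therefore
$$
cK^{0.9}\le\operatorname{Re}\kappa_\nu\le|\kappa_\nu|\le K\qquad(\lambda\in\mathcal R).\tag{3.3}
$$

Given $K$, let $k_1$ be the least $k\ge k_0$ with $\ell_k\ge K^{10}$. Split
$$
q=q^\flat+q^\sharp,\qquad q^\sharp=\sum_{k\ge k_1}q_k .
$$
Then $q^\sharp$ is $2\pi/\ell_{k_1}$-periodic in each $z_i$. If $k_1=k_0$, then $q^\flat=0$. Otherwise (2.1) shows that $q^\flat$ is supported in $x\ge\delta_{k_1}\ge K^{-1/100}$. In both cases $\delta_{k_1}\ge K^{-1/2}$.

**Lemma 2.** *Let $\lambda\in\mathcal R$ and $\nu\in\mathbb Z^{d-1}$. There is a holomorphic family $V_\alpha\in L^2(M)$, for $\alpha\in\mathbb C^{d-1}$ with $|\alpha|\le K^{1/2}$, whose $z$-frequencies lie in $\nu+\ell_{k_1}\mathbb Z^{d-1}$, such that*
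$$
\|e^{cK^{0.9}x}V_\alpha\|\le C,\qquad\text{and}\qquad \|P_{\nu+\alpha}-e_\alpha V_\alpha\|\le Ce^{-K^{0.8}}\ \text{ if }\alpha\in\mathbb Z^{d-1}.
$$
*Moreover,*
$$
|S_{\nu\nu'}|\le C\exp\big(-\max(K_\nu,K_{\nu'})^{0.8}\big)\qquad(\nu'\ne\nu).\tag{3.4}
$$

Nonzero $\alpha$ will be needed only in Section 7.

*Proof.* For $j\in\nu+\ell_{k_1}\mathbb Z^{d-1}$ we have $K_j\ge K$ and $|\kappa_{j+\alpha}^2-\kappa_j^2|\le3K_j^{3/2}$. By (3.3), $\kappa_{j+\alpha}$ is holomorphic in $\alpha$ and $|\kappa_{j+\alpha}-\kappa_j|\le CK_j^{0.6}$. So $\operatorname{Re}\kappa_{j+\alpha}\ge2\gamma$, with $\gamma=cK^{0.9}$.

Let $G_\alpha$ act on frequency $j$ as $(\kappa_{j+\alpha}^2-\partial_x^2)^{-1}$, with our boundary conditions. Its kernel is bounded by $C\gamma^{-1}e^{-2\gamma|x-x'|}$. Thus $G_\alpha$ has norm at most $C\gamma^{-2}$ for the weighted norm $\|e^{\gamma x}\cdot\|$.

Multiplication by $q^\sharp$ preserves this set of frequencies. Define $V_\alpha$ by applying $(I+G_\alpha q^\sharp)^{-1}$ to the function $E_\nu$ with $\kappa_\nu$ replaced by $\kappa_{\nu+\alpha}$. The Neumann series gives holomorphy and the weighted bound. For integer $\alpha$,
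$$
P_{\nu+\alpha}-e_\alpha V_\alpha=-G(q^\flat e_\alpha V_\alpha),
$$
which has norm at most $Ce^{-cK^{0.89}}$.

For (3.4), symmetry lets us assume $|\nu'|\le|\nu|$. With $V_0$ constructed for $-\nu$,
$$
S_{\nu\nu'}=(q^\sharp E_{\nu'},V_0)+O(e^{-K^{0.8}}).
$$
The pairing vanishes because $0<|\nu-\nu'|<\ell_{k_1}$. ∎

## 4. The signal produced by the initial state

Let $\sigma(z)$ be either $1$ or $\prod_i\operatorname{sgn}(\sin z_i)$. It is locally constant near each $Z_k$, so $\sigma q$ is smooth.

**Lemma 3.** *(i) If $\operatorname{Re}\lambda\ge\Lambda$ and $P\in L^2(M)$ solves $(\lambda^2-\Delta+q)P=0$, then*
$$
|(\sigma q,P)|\le C\|P\|\exp\big(-(|\lambda|\operatorname{Re}\lambda)^{0.49}-\ell_{k_0}^{0.49}\big).
$$
*(ii) If $\lambda\in\mathcal R$, then $|(\sigma q,P_\nu)|\le Ce^{-K^{0.8}}$.*

*Proof.* **Layers with $\ell_k\ge|\lambda|$.** On $Z_k$ we have $q=q_k$, so $\sigma q_k=(-\Delta+q)^\ell(\sigma\psi_\ell)$. Integration by parts and (2.5) give
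$$
|(\sigma q_k,P)|=|\lambda|^{2\ell}|(\sigma\psi_\ell,P)|\le Ce^{-\ell_k}\|P\|.\tag{4.1}
$$
These layers contribute at most $Ce^{-\max(|\lambda|,\ell_{k_0})}\|P\|$, which suffices for (i). Part (ii) follows by applying (4.1) to $q^\sharp$ and Lemma 2 to $q^\flat$.

**Layers with $\ell_k<|\lambda|$.** Put $\Xi=(|\lambda|\operatorname{Re}\lambda)^{1/2}$. Then $\ell_k<\Xi^2$, so $\delta_{k+1}\ge\Xi^{-1/200}$.

On $I_k\times\mathbb T$ we have $q=Q:=\sum_{i\le k+1}q_i$, and $\|Q\|_{k+1}\le1$. Use the norms
$$
|f|_\rho=\int\|\mathcal F_xf(\xi,\cdot)\|_{L^2(\mathbb T)}\,e^{\rho|\delta_{k+1}\xi|^\beta}d\xi ,
$$
where the Fourier transform $\mathcal F_x$ is normalized as in Section 2. Multiplication by $Q$ has norm at most $1$ for each of them.

The operator $R=(\lambda^2-\Delta_z+Q)^{-1}$ acts separately for each $x$, so it preserves supports in $x$. By (3.1) and a Neumann series, $|Rf|_\rho\le2\Xi^{-2}|f|_\rho$.

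Set $f_0=\sigma q_k$ and $f_{i+1}=\partial_x^2Rf_i$. Then
$$
(\lambda^2-\Delta+q)Rf_i=f_i-f_{i+1},
$$
and $Rf_i\in H^2$ has compact support in $I_k\times\mathbb T$. Hence $(f_0,P)=(f_n,P)$ for every $n$. As in (2.2),
$$
|f_n|_0\le\Big(\frac{2(2n)^{2/\beta}}{(\delta_{k+1}\Xi)^2}\Big)^n\|q_k\|_k .
$$
Taking $n=\lfloor c(\delta_{k+1}\Xi)^\beta\rfloor$ gives
$$
|(\sigma q_k,P)|\le Ce^{-c\,\Xi^{0.985}}\|q_k\|_k\|P\|.
$$
Sum over these layers and use $\ell_{k_0}^{0.49}\le\Xi^{0.98}$. ∎

## 5. The reflection is much larger than the signal

**Lemma 4.** *If $\operatorname{Re}\kappa>0$ and $L=\log|\kappa|$ is large, then*
$$
\Big|\int_0^\infty e^{-2\kappa x-\log^2x}\,dx\Big|\ge c\,e^{-L^2-3L}.
$$

*Proof.* Write $\log(2\kappa)=l+i\vartheta$, with $|\vartheta|<\pi/2$. Substitute $x=e^s/(2\kappa)$ for real $\kappa$ and continue analytically. The integral equals
$$
(2\kappa)^{-1}e^{-(l+i\vartheta)^2}\int_{\mathbb R}e^{2i\vartheta s-\Phi(s)}ds,\qquad \Phi(s)=e^s+s^2-(2l+1)s .
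$$
The convex function $\Phi$ has its minimum at a point $s_*$ with $e^{s_*}\sim2l$, and $\Phi''\asymp l$ on $|s-s_*|\le1$. By convexity, all but a fraction $o(1)$ of the mass of $e^{-\Phi}$ lies in $|s-s_*|\le1/4$.

On that interval $|2\vartheta(s-s_*)|\le\pi/4$. So the last integral has modulus at least $\frac12\int e^{-\Phi}\ge\frac12\int_0^1e^{-\Phi}\ge c$. Finally, $l=L+\log2$. ∎

**Proposition 5.** *For $\lambda\in\mathcal R$ and all $\nu$, we have $|S_{\nu\nu}|\ge e^{-2\log^2K}$.*

*Proof.* Write $\kappa=\kappa_\nu$ and $L=\log|\kappa|\ge\log\Lambda$. Put
$$
\tilde E=e^{-\kappa x}e_\nu,\qquad D=-\kappa\partial_x+i\nu\cdot\nabla_z .
$$
Then $E_\nu-\tilde E=O(e^{-\operatorname{Re}\kappa})$ uniformly on $M$, and
$$
(\lambda^2-\Delta+q)(\tilde Ev)=\tilde E(-\Delta-2D+q)v .
$$

In Steps 1 and 2, fix $k\ge k_1$, so that $K\le\ell^{1/10}$. In these steps $O(\cdot)$ refers to the norm $\|\cdot\|_{k,1/2}$. By (2.2) with $\epsilon=1/(4k+4)$, we may take $2k+2$ derivatives in passing from $\rho=1$ to $\rho=1/2$. Each $\partial_x$ then costs at most $\ell^{1/10}$, and each $2D$ costs at most $\ell^{1/5}m$.

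**Step 1: a corrector.** Put
$$
v_k=\sum_{j=0}^{k-1}(2D)^j\psi_{j+1}.
$$
It is supported in $Z_k$, and its $j$-th term is $O(h(5\ell^{1/5}/m)^j)$. Since $-\Delta\psi_{j+1}=\psi_j-q_k\psi_{j+1}$, the sum telescopes:
$$
(-\Delta-2D+q_k)v_k=q_k-r_k,\qquad r_k=(2D)^k\psi_k+\sum_{j=0}^{k-1}(2D)^j(q_k\psi_{j+1})-q_kv_k .
$$
By (2.5) and $\ell^{-k}\le h$, we have $r_k=O(m^2h^2)$.

**Step 2: the contribution of one layer.** We claim that
$$
F_k:=\langle q_k(1-v_k)\rangle=-(a_k^2)''+\kappa(a_k^2)'-4\nu_1^2a_k^2+O(\ell^{-1}h^2).\tag{5.1}
$$
The function $\phi=1-\psi_1$ satisfies $\Delta\phi=q_k\phi$. Therefore
$$
\phi\psi_j=-\Delta(\phi\psi_{j+1})+2\operatorname{div}(\psi_{j+1}\nabla\phi).
$$
The means $\mu_j=\langle\phi\psi_j\rangle$ thus obey $\mu_j=-\mu_{j+1}''-2\langle\psi_{j+1}\partial_x\psi_1\rangle'$. Iterating and using (2.5),
$$
\mu_1''=(-1)^k\partial_x^{2k+2}\mu_{k+1}+2\sum_{j=1}^k(-1)^j\partial_x^{2j+1}\langle\psi_{j+1}\partial_x\psi_1\rangle=O(\ell^{-1}h^2).
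$$

Now take the terms of $v_k$ in order. Since $\langle\psi_1\rangle=\langle\psi_1^2\rangle+\mu_1$, (2.6) gives
$$
\langle q_k(1-\psi_1)\rangle=-\langle\psi_1\rangle''=-(a_k^2)''+O(\ell^{-1}h^2).
$$
By evenness, $\langle q_k\nabla_z\psi_2\rangle=0$. So (2.6) gives
$$
-\langle q_k\,2D\psi_2\rangle=2\kappa\langle q_k\partial_x\psi_2\rangle=\kappa(a_k^2)'+O(\ell^{-1}h^2).
$$
By (2.6) and (2.4),
$$
-\langle q_k(2D)^2\psi_3\rangle=-4m^{-2}\langle p_kD^2p_k\rangle+O(\ell^{-1}h^2)=-4\nu_1^2a_k^2+O(\ell^{-1}h^2).
$$
The terms with $j\ge3$ contribute $O(\ell^{3/5}m^{-1}h^2)$. This proves (5.1).

**Step 3: the remainder.** The function $\tilde P=E_\nu-\tilde E\sum_{k\ge k_1}v_k$ is smooth on $\overline M$ and satisfies the same boundary conditions as $P_\nu$. Hence $P_\nu=\tilde P-G\varrho$, where
$$
\varrho=q(E_\nu-\tilde E)+\tilde E\Big(q^\flat+\sum_{k\ge k_1}r_k\Big).
$$
By (3.3), $\operatorname{Re}\kappa\ge c|\kappa|^{0.9}$. On layers with $L_k\le0.89L$ we therefore have $|\tilde E|\le e^{-c|\kappa|^{0.01}}$. On the other layers, use $m_k^2h_k=e^{-(1/2+o(1))L_k^2}$ and $m_k^2h_k^2=e^{-(1+o(1))L_k^2}$. Since $0.89^2>0.78$,
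$$
\|qE_{-\nu}\|\le Ce^{-0.39L^2},\qquad \|\varrho\|\le Ce^{-0.78L^2}.
$$
As $S_{\nu\nu}=(qE_{-\nu},P_\nu)$, it follows that
$$
S_{\nu\nu}=\sum_{k\ge k_1}\int e^{-2\kappa x}F_k\,dx+O(e^{-1.17L^2}).\tag{5.2}
$$

**Step 4: summation.** By (2.3), the errors in (5.1) contribute to (5.2) at most
$$
C\sum_k\ell_k^{-1}h_k^2\exp(-ce^{\beta(L-L_k)}).
$$
The terms with $L_k\le L-3\log L$ sum to at most $Ce^{-cL^{2.9}}$. Since $\ell_k^{-1}h_k^2\le e^{-L_k^2-cL_k^{3/2}}$, the others sum to at most $Ce^{-L^2-cL^{3/2}}$.

Integrate the main terms of (5.1) by parts. The sum $\sum_{k\ge k_1}a_k^2$ is at most $1$, and it equals $e^{-\log^2x}$ for $0<x\le K^{-1/2}$. Replacing it by $e^{-\log^2x}$ on all of $(0,\infty)$ costs at most $CK^2e^{-cK^{0.4}}$. We obtain
$$
S_{\nu\nu}=-(2\kappa^2+4\nu_1^2)\int_0^\infty e^{-2\kappa x-\log^2x}\,dx+O\big(e^{-L^2-cL^{3/2}}\big).
$$
By (3.1), $|2\kappa^2+4\nu_1^2|=2\big|\lambda^2+|\nu|^2+2\nu_1^2\big|\ge1$. Lemma 4 now gives $|S_{\nu\nu}|\ge e^{-2L^2}$, and $L\le\log K$. ∎

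## 6. Proof of the theorem in cases (A) and (B)

Put $\varepsilon_0=\exp(-\frac12\ell_{k_0}^{0.49})$. Let $Y$ be the space of sequences with finite norm $\|f\|_Y=\sup_\nu e^{|\nu|^{1/3}}|f_\nu|$.

**Lemma 6.** *Suppose $b_\nu(\lambda)$ and $\mathcal E_{\nu\nu'}(\lambda)$ are holomorphic on $\mathcal R$ and*
$$
|b_\nu|\le C\varepsilon_0\,e^{-|\lambda|^{0.93}-\frac12K_\nu^{0.4}},\qquad |\mathcal E_{\nu\nu'}|\le CK_{\nu'}e^{-K_\nu^{0.4}}.\tag{6.1}
$$
*Then $(S+\mathcal E)f=-b$ has a unique solution $f(\lambda)\in Y$. It is holomorphic, and $\|f\|_Y\le C\varepsilon_0e^{-|\lambda|^{0.93}}$.*

*Proof.* Divide row $\nu$ by $S_{\nu\nu}$. By (3.4) and Proposition 5, the resulting matrix differs from the identity by an operator on $Y$ of norm at most
$$
C\sup_{K\ge\Lambda}K\exp\big(K^{1/3}+2\log^2K-K^{0.4}\big)\le\tfrac12 .
$$
The new right side has norm at most $C\varepsilon_0e^{-|\lambda|^{0.93}}$. Sum the Neumann series. ∎

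For a holomorphic Banach-space-valued function $F$ on $\mathcal R$ bounded by $C|\lambda|^Ce^{-|\lambda|^{0.93}}$, define
$$
\mathcal IF(t)=\frac1{2\pi i}\int_{\partial\mathcal R}e^{\lambda t}F(\lambda)\,d\lambda ,
$$
with the contour oriented upwards. On the contour, $\operatorname{Re}\lambda\le\Lambda+|\lambda|^{0.9}$. So $\mathcal IF$ is smooth on all of $\mathbb R$, and $\partial_t\mathcal IF=\mathcal I(\lambda F)$. Closing the contour to the right shows that $\mathcal IF=0$ for $t\le0$.

Take $\sigma=\prod_i\operatorname{sgn}(\sin z_i)$ in case (A) and $\sigma=1$ in case (B). Set
$$
b_\nu=\lambda^{-1}(\sigma q,P_{-\nu}),\qquad \mathcal E=0 .
$$
In $\mathcal R$ we have $(|\lambda|\operatorname{Re}\lambda)^{0.49}\ge c|\lambda|^{0.931}$. The geometric mean of the two bounds in Lemma 3 therefore gives (6.1). With $f$ from Lemma 6, define
$$
\hat w=\sum_\nu f_\nu E_\nu,\qquad w=\mathcal I\hat w .
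$$
Since $\|E_\nu\|_{C^r}\le C_rK_\nu^r$, the function $w$ is a smooth solution of the free wave equation on $\mathbb R\times\overline M$. It vanishes for $t\le0$, and
$$
\|w\|_{C^r([0,T]\times\overline M)}\le C_{r,T}\,e^{T\Lambda}\varepsilon_0\longrightarrow0\qquad(k_0\to\infty).\tag{6.2}
$$

Let $u$ solve
$$
\partial_t^2u+Au=\sigma q+qw,\qquad u(0)=\partial_tu(0)=0 .
$$
Then $u=u_1+\mathcal I(G(q\hat w))$, where $u_1$ is the solution with source $\sigma q$. This source vanishes to infinite order on $\partial M$, so it lies in the domain of every power of $A$. Hence $u\in C^\infty([0,\infty);D(A))$, and $u$ is smooth by elliptic regularity.

We now compute the flux of $u$. Since $A\ge-1$, we have $\|u_1(t)\|_{H^2}\le Ce^{2t}$. By (3.2), the $\nu$-th Fourier coefficient of $\partial_xu_1|_{x=0}$ has Laplace transform $b_\nu$. Lemma 3(i) allows us to invert this transform on the line $\operatorname{Re}\lambda=\Lambda$.

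Between that line and $\partial\mathcal R$, for large $|\lambda|$,
$$
(|\lambda|\operatorname{Re}\lambda)^{0.49}\ge c|\lambda|^{0.03}\operatorname{Re}\lambda .
$$
So Lemma 3(i) also allows us to move the contour to $\partial\mathcal R$, for each $t\ge0$. Consequently,
$$
\langle e_{-\nu}\,\partial_xu|_{x=0}\rangle=\mathcal I\big(b_\nu+(Sf)_\nu\big)=0\qquad\text{for all }\nu\text{ and all }t\ge0 .
$$

Replace $w$ and $u$ by their real parts, and extend $q,w,u$ evenly across $x=\pi/2$. The extensions are smooth, by the Neumann condition and elliptic regularity.

In case (A), $S$ commutes with each reflection $z_i\mapsto-z_i$, and $b$ is odd under it. By the uniqueness in Lemma 6, $f$ is odd. Hence $w$ and $u$ are odd in each $z_i$ and vanish on the walls.

In both cases $\sigma=1$ on $\Omega$, $u=0$ on $\partial\Omega$, and $\partial_nu=0$ on $\Gamma$. Set $g=(1+w)|_{\partial\Omega}$. The solutions of (1.1) are then
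$$
y[0]=1+w,\qquad y[q]=1+w-u,
$$
and their fluxes agree on $(0,\infty)\times\Gamma$. The remaining assertions follow from Section 2 and (6.2). ∎

## 7. Proof of the theorem in case (C)

Regard $B=(0,x_0)\times(0,\pi)^{d-1}$ as a subset of both $M$ and $\Omega$, and normalize the pairing on $\Omega$ as on $M$. The potential is $q_\Omega=\mathbf 1_Bq$. It is smooth on $\mathbb R^d$, because the sets $Z_k$ avoid the walls and lie in $x<x_0/2$.

Choose a Gevrey function $\eta(z)$, compactly supported in $(0,\pi)^{d-1}$, with $\eta=1$ on $\Gamma$. Put $N=[0,x_0/2]\times\operatorname{supp}\eta$. Choose $\zeta\in C_c^\infty([0,x_0)\times(0,\pi)^{d-1})$ equal to $1$ near $N$.

**Step 1: localization.** The solution on $M$ with boundary value $\eta e_\nu$ is $W_\nu=\sum_j\hat\eta(j)P_{\nu+j}$. We claim that
$$
\|W_\nu\|_{L^2(M\setminus N)}\le Ce^{-K^{0.4}}\qquad(\lambda\in\mathcal R).\tag{7.1}
$$
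In the region $x\ge x_0/2$, use Lemma 2 for $|j|\le K^{1/2}$ and the decay of $\hat\eta$ for the other $j$.

For the region $z\notin\operatorname{supp}\eta$, let $n=\lceil K^{0.4}\rceil$, and let $\mathcal T(\alpha)$ be the Taylor polynomial of $V_\alpha$ of degree less than $n$. By Cauchy's estimates, the homogeneous Taylor term of degree $i$ has norm at most $C(|\alpha|K^{-1/2})^i$. Treating $|j|\le K^{1/2}/2$ and $|j|>K^{1/2}/2$ separately, we get
$$
\|P_{\nu+j}-e_j\mathcal T(j)\|\le C(2|j|K^{-1/2})^n+Ce^{-K^{0.8}}\qquad\text{for all }j .
$$
Now $\sum_j|\hat\eta(j)||j|^n\le Cn^{n/\beta}$ and $2n^{1/\beta}K^{-1/2}\le e^{-1}$. So $W_\nu$ differs from $\sum_j\hat\eta(j)e_j\mathcal T(j)$ by $O(e^{-K^{0.4}})$ in $L^2$. The latter sum is a finite combination of derivatives of $\eta$ with coefficients in $L^2(M)$, so it vanishes for $z\notin\operatorname{supp}\eta$. This proves (7.1).

The same proof works for the zero potential. We mark the objects associated with it by a superscript $0$.

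**Step 2: transfer to $\Omega$.** Let $G_\Omega=(\lambda^2-\Delta+q_\Omega)^{-1}$, with Dirichlet conditions. Set
$$
W_\nu^\Omega=\zeta W_\nu+G_\Omega[\Delta,\zeta]W_\nu,\qquad E_\nu^\Omega=\zeta E_\nu+G^0_\Omega[\Delta,\zeta]E_\nu .
$$
These solve the homogeneous equations in $\Omega$ with potentials $q_\Omega$ and $0$. The boundary value of $W^\Omega_\nu$ is $\eta e_\nu$ on $\Sigma$ and zero elsewhere.

By (3.1), $G_\Omega:H^{-1}\to L^2$ is uniformly bounded. Also $[\Delta,\zeta]W=2\operatorname{div}(W\nabla\zeta)-W\Delta\zeta$. Hence $\|W_\nu^\Omega\|\le C$ for $\operatorname{Re}\lambda\ge\Lambda$, and (7.1) gives
$$
\|W_\nu^\Omega-\mathbf 1_NW_\nu\|\le Ce^{-K^{0.4}}\qquad(\lambda\in\mathcal R).\tag{7.2}
$$
The same holds for the zero potential. Define
$$
b_\nu=\lambda^{-1}(q_\Omega,W^\Omega_{-\nu})_\Omega,\qquad
\mathcal E_{\nu\nu'}=(q_\Omega E^\Omega_{\nu'},W^\Omega_{-\nu})_\Omega-(qE_{\nu'},W_{-\nu})_M .
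$$

**Step 3: verification of (6.1).** The proof of Lemma 3(i) applies to $(q_\Omega,W^\Omega_{-\nu})_\Omega$. Multiply $\psi_j$ and $Q$ by $\mathbf 1_B$, and replace $\Delta_z$ on $\mathbb T$ by the Dirichlet Laplacian on $\mathcal O$. No boundary terms appear, since both $Rf_i$ and $W^\Omega_{-\nu}$ vanish on $I_k\times\partial\mathcal O$.

Also, (7.1), (7.2) and Lemma 3(ii) with $\sigma=1$ give
$$
(q_\Omega,W^\Omega_{-\nu})_\Omega=\sum_j\hat\eta(j)(q,P_{j-\nu})+O(e^{-K^{0.4}})=O(e^{-K^{0.4}}).
$$
The geometric mean of these two bounds is the required estimate for $b_\nu$.

Next, $G_\Omega^0(q_\Omega W^\Omega_{-\nu})=W^{0,\Omega}_{-\nu}-W^\Omega_{-\nu}$. Therefore
$$
(q_\Omega E^\Omega_{\nu'},W^\Omega_{-\nu})_\Omega=(q_\Omega\zeta E_{\nu'},W^\Omega_{-\nu})_\Omega+\big([\Delta,\zeta]E_{\nu'},\,W^{0,\Omega}_{-\nu}-W^\Omega_{-\nu}\big)_\Omega .
$$
The function $[\Delta,\zeta]E_{\nu'}$ vanishes on $N$ and has norm at most $CK_{\nu'}$. So (7.1) and (7.2) give the required estimate for $\mathcal E$.

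**Step 4: conclusion.** Take $f$ from Lemma 6, and put
$$
\hat w=\sum f_\nu E_\nu,\qquad \hat w^\Omega=\sum f_\nu E_\nu^\Omega,\qquad w=\mathcal I\hat w^\Omega .
$$
By elliptic regularity, each $C^r$ norm of $E^\Omega_\nu$ grows at most polynomially in $K_\nu$. So $w$ is a smooth free wave in $\Omega$, vanishes for $t\le0$, and satisfies (6.2) on $\overline\Omega$.

Let $u$ solve $(\partial_t^2-\Delta+q_\Omega)u=q_\Omega(1+w)$ with zero initial and Dirichlet data. As in Section 6, $u$ is smooth. By Green's formula and the same contour shift, the $\nu$-th Fourier coefficient of $\eta\,\partial_xu|_\Sigma$ is obtained by applying $\mathcal I$ to
$$
b_\nu+(q_\Omega\hat w^\Omega,W^\Omega_{-\nu})_\Omega
=b_\nu+(\mathcal Ef)_\nu+(q\hat w,W_{-\nu})_M
=(q\hat w,\,W_{-\nu}-P_{-\nu})_M .
$$
By (3.2), the last expression is the $\nu$-th Fourier coefficient of $(\eta-1)\,\partial_xG(q\hat w)|_{x=0}$. Thus
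$$
\eta\,\partial_xu|_\Sigma=(\eta-1)\,\mathcal I\big(\partial_xG(q\hat w)|_{x=0}\big).
$$
Since $\eta=1$ on $\Gamma$, we get $\partial_nu=0$ on $(0,\infty)\times\Gamma$.

Take real parts and set $g=(1+w)|_{\partial\Omega}$. Then $y[0]=1+w$ and $y[q_\Omega]=1+w-u$ have all the stated properties. ∎
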